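\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}

\title{The $C^*$--ISR Property for $C^*$--Simple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $\Gamma$ be a $C^*$--simple group. We prove that every nonzero
$C^*$--subalgebra of $C_r^*(\Gamma)$ which is invariant under conjugation by
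$\Gamma$ is the reduced $C^*$--algebra of a normal subgroup. Consequently, a
non-amenable group has the $C^*$--ISR property if and only if it is
$C^*$--simple.
\end{abstract}
\maketitle

\section{Introduction}
A discrete group $\Gamma$ acts by conjugation on its von Neumann algebra
$L(\Gamma)$ and on its reduced $C^*$--algebra $C_r^*(\Gamma)$. Each normal
subgroup generates an invariant subalgebra of both. Following work of
Alekseev--Brugger~\cite{AB21} and Chifan--Das~\cite{CD20}, Kalantar and
Panagopoulos~\cite{KP23} proved that for higher rank lattices $L(\Gamma)$ has no
other invariant subalgebras. This phenomenon, called \emph{invariant subalgebra
rigidity} (ISR), has since been found in many other groups (see, for instance,
\cite{AJ23,CDS23,DJ24,AKP26}).

Its $C^*$--algebraic counterpart was introduced by Amrutam and
Jiang~\cite{AJ26}. One says that $\Gamma$ has the \emph{$C^*$--ISR property} when
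the algebras $C_r^*(N)$, with $N\triangleleft\Gamma$, exhaust the unital
invariant $C^*$--subalgebras of $C_r^*(\Gamma)$. As observed in \cite{AJ26},
ideals are an obstruction. If $J$ is a nonzero proper ideal, then $J+\CC1$ is an
invariant subalgebra which lies in no $C_r^*(N)$ with $N\neq\Gamma$. The
$C^*$--ISR property then forces $J$ to have codimension one, and so $\Gamma$ to
be amenable. A non-amenable group with this property is therefore
\emph{$C^*$--simple}, that is, $C_r^*(\Gamma)$ is simple.

The known sufficient conditions are much stronger. The property was proved for
torsion-free acylindrically hyperbolic groups in \cite{AJ26}, and for
$\mathrm{PSL}_n(\mathbb Z)$, $n\geq3$, by Amrutam~\cite{Amr26}. Most recently,
Amrutam, Klisse and Pagliero~\cite{AKP26} obtained it for inner $C^*$--selfless
groups and their finite products. These include the Zariski-dense subgroups of
$\mathrm{PSL}_n(\mathbb R)$. For a general $C^*$--simple group, Amrutam and
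Kalantar~\cite[Theorem~1.3]{AK20} showed that an invariant subalgebra has no
nontrivial invariant ideals. We prove that $C^*$--simplicity alone suffices for
the full conclusion.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a $C^*$--simple group and let $A\subseteq C_r^*(\Gamma)$ be a
nonzero $\Gamma$--invariant $C^*$--subalgebra. Then $A=C_r^*(N)$ for some normal
subgroup $N\triangleleft\Gamma$.
\end{theorem}

\begin{corollary}
A non-amenable discrete group has the $C^*$--ISR property if and only if it is
$C^*$--simple.
\end{corollary}

Thus, for a $C^*$--simple group, the $C^*$--algebra generated by the conjugates
of an element $a$ contains every group unitary that occurs in the Fourier series
of $a$. No approximation property is needed for this.

The theorem applies to every linear group with trivial amenable
radical~\cite{BKKO17}. In particular, the conditional expectation assumed in the
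$C^*$--algebraic result of \cite{KP23} always exists. It also applies to
Thompson's group $V$~\cite{LBMB18}, to non-cyclic free Burnside groups of large
odd exponent~\cite{OO14}, and to Tarski monsters~\cite{KK17,BKKO17}. Groups of
finite exponent lie outside all the classes mentioned above, since inner
$C^*$--selfless groups satisfy no law. By \cite{AJ26}, the only countably
infinite groups for which our theorem does not decide the $C^*$--ISR property are
the simple amenable ones. The proof is outlined in Section~\ref{sec:strategy}.

\section{General strategy}\label{sec:strategy}
The arguments of \cite{AJ26,Amr26,AKP26} isolate a group unitary inside $A$ by
means of elements in free or generic position. An arbitrary $C^*$--simple group
offers no such elements. We study instead the irreducible representations of
$A$, and the main difficulty is to prove that $A$ is simple.

Until \S\ref{ssec:end}, all groups are countable. We write $x^g=g^{-1}xg$, both
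for elements and for subsets, and convergence of subgroups means pointwise
convergence of indicator functions. The standard facts (C1)--(C5) are collected
in \S\ref{ssec:facts}. The simplicity of $A$ will come from the following
statement about subgroups.

\begin{theorem}\label{thm:subgroups}
Let $\Gamma$ be $C^*$--simple and let $S\leq H\leq\Gamma$, with $S$ amenable.
Suppose that $H^{\gamma_n}\to\Gamma$ for every sequence $(\gamma_n)$ in $\Gamma$
such that $S^{\gamma_n}\to\{e\}$. Then $H=\Gamma$.
\end{theorem}

For a finitely generated group this follows at once from Kennedy's criterion
(C2), because $\Gamma$ is then isolated among its subgroups. We shall apply it to
a normal subgroup over which we have no control, so the general case is needed
even when the original group is finitely generated. We first show how it is used.

\begin{proposition}\label{prop:inner}
Let $\Gamma$ be $C^*$--simple and let $A\subseteq C_r^*(\Gamma)$ be a unital
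invariant $C^*$--subalgebra. Then $A$ is simple, and there is
$N\triangleleft\Gamma$ such that $A\subseteq C_r^*(N)$ and
$\sigma_g:=\Ad\lambda(g)|_A$ is an inner automorphism of $A$ for every $g\in N$.
\end{proposition}
\begin{proof}[Proof, assuming Theorem~\ref{thm:subgroups}]
Extend a pure state of $A$ to $C_r^*(\Gamma)$ and apply (C5). This shows that the
canonical trace $\tau_0$, restricted to $A$, is a limit of pure states. If two
ideals of $A$ have zero product, every pure state vanishes on one of them, and
hence so does the faithful state $\tau_0$. Thus $A$ is prime.

Let $N$ be the set of $g\in\Gamma$ for which there is a nonzero ideal $J_g$ of
$A$ such that $\pi\circ\sigma_g\cong\pi$ for every irreducible representation
$\pi$ with $\pi(J_g)\neq0$. Since $A$ is prime, $N$ is a normal subgroup.

\smallskip\noindent
\textit{Step 1: there is an irreducible representation $\pi$ of $A$ such that
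$\pi\circ\sigma_g\not\cong\pi$ for all $g\notin N$.}
This is a category argument of a familiar kind (compare \cite{Kis81,OP82}). The
pure states of $A$ form a Polish space, and the map $\rho\mapsto\pi_\rho$ onto
the spectrum of $A$ is open \cite[\S4.3]{Ped79}. For $g\notin N$ and a unitary
$u\in A$, consider the closed set
\[
 Z_{g,u}=\{\rho\text{ pure}:\ \|\rho\circ\sigma_g-\rho\circ\Ad u\|\leq1\}.
\]
Pure states at distance less than $2$ are equivalent, so
$\pi_\rho\circ\sigma_g\cong\pi_\rho$ for $\rho\in Z_{g,u}$. Since $g\notin N$,
this set has empty interior. Conversely, if $\pi_\rho\circ\sigma_g\cong\pi_\rho$,
then $\rho\circ\sigma_g=\rho\circ\Ad u$ for some unitary $u\in A$, by Kadison's
transitivity theorem. So $\rho\in Z_{g,u'}$ for some $u'$ in a fixed countable
dense set of unitaries. Baire's theorem now gives $\pi$.

\smallskip\noindent
\textit{Step 2: $A\subseteq C_r^*(N)$.}
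Let $\pi$ be any irreducible representation of $A$, and let $\varphi$ be a state
of $C_r^*(\Gamma)$ extending a vector state of $\pi$. Then
\begin{equation}\label{eq:orth}
 \pi\circ\sigma_g\not\cong\pi\quad\Longrightarrow\quad
 \varphi(b\lambda(g))=0\ \text{ for all }b\in A.
\end{equation}
Indeed, if $\xi$ is the GNS vector of $\varphi$, the subspaces $\overline{A\xi}$
and $\lambda(g)\overline{A\xi}$ carry inequivalent irreducible representations of
$A$, and so are orthogonal.

Take $\pi$ from Step~1. Let $a\in A$ and put $x=a-E_N(a)$, where $E_N$ is the
canonical expectation onto $C_r^*(N)$. Both $x$ and $E_N(a)^*x$ lie in the closed
span of $\lambda(\Gamma\setminus N)$. Hence \eqref{eq:orth} gives
$\varphi(x^*x)=\varphi(a^*x)-\varphi(E_N(a)^*x)=0$. The same holds for every
conjugate of $a$, and $E_N$ is equivariant. Thus all conjugates of $\varphi$
vanish at $x^*x$. By (C5) we get $\tau_0(x^*x)=0$, that is, $a=E_N(a)$.

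\smallskip\noindent
\textit{Step 3: $A$ is simple.}
Let $J$ be a maximal ideal of $A$, let $\pi$ be an irreducible representation
with kernel $J$, and put $H=\{g\in N:\sigma_g(J)=J\}$. By \eqref{eq:orth}, there
is a state $\varphi$ of $C_r^*(N)$ which vanishes on $J$ and on
$\lambda(N\setminus H)$. These properties pass to limits of $H$--conjugates. By
(C5) applied to $H$, we may therefore assume that $\varphi$ vanishes on
$\lambda(N\setminus S)$ for an amenable subgroup $S\leq H$.

Suppose that $\gamma_n\in N$ and $S^{\gamma_n}\to\{e\}$. Then the states
$\varphi\circ\Ad\lambda(\gamma_n)$ converge to $\tau_0$, and they vanish on
$\ker(\pi\circ\sigma_{\gamma_n})$. Fix $g\in N$. Since $\tau_0(J_g)\neq0$, the
representation $\pi\circ\sigma_{\gamma_n}$ is nonzero on $J_g$ for large $n$. Its
kernel is then fixed by $\sigma_g$, which means that $g\in H^{\gamma_n}$. Thus
$H^{\gamma_n}\to N$. The group $N$ is $C^*$--simple by (C3), so
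Theorem~\ref{thm:subgroups} gives $H=N$. By (C1), the $N$--invariant ideal $J$
contains $\tau_0(a^*a)1$ for each $a\in J$. Hence $J=0$.

\smallskip
Now $J_g=A$ for every $g\in N$. By Kishimoto's theorem~\cite{Kis81}, an outer
automorphism of a separable simple $C^*$--algebra maps some pure state to an
inequivalent one. So $\sigma_g$ is inner.
\end{proof}

Proposition~\ref{prop:inner} allows us to write $\lambda(g)=u_gv_g$ for
$g\in N$, where $u_g\in A$ and $v_g$ commutes with $A$. Taking traces expresses
$\delta_e$ as a product of two characters. This reduction comes from the von
Neumann algebraic work of Chifan--Das~\cite{CD20} and Dudko--Jiang~\cite{DJ24}.
We deal with such products in \S\ref{ssec:characters}.

Theorem~\ref{thm:subgroups} is proved in Section~\ref{sec:main}. Assuming
$H\neq\Gamma$, we consider $C^*$--simple subgroups obtained by intersecting
limits of conjugates of $H$. The centralizer of a suitable such subgroup turns
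out to contain a limit of conjugates of $S$. Using this, we shrink the subgroup
so that its centralizer gains an element of a finite set fixed in advance. The
step can always be repeated, which is absurd.

\section{Notation and Preliminaries}
\subsection{Notation}
We write $\Sub(\Gamma)\subseteq\{0,1\}^\Gamma$ for the compact metrizable space
of subgroups of $\Gamma$. The amenable subgroups form a closed subset. The
centralizer and the normalizer of $K$ in $\Gamma$ are $C_\Gamma(K)$ and
$N_\Gamma(K)$. For a function $\varphi$ on $\Gamma$ and a finite set $F$, put
$\varphi[F]=\sum_{g\in F}\varphi(g)$. A finite set
$F\subseteq\Gamma\setminus\{e\}$ is \emph{confining} for a subgroup $M$ if there
is an amenable subgroup $S\leq M$ such that $F^u\cap S\neq\varnothing$ for every
$u\in M$. By compactness, this is a closed condition on $M$. The trivial group
counts as $C^*$--simple.

\subsection{\texorpdfstring{$C^*$}{C*}--simplicity}\label{ssec:facts}
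We use the following known results.
\begin{enumerate}
\item[(C1)] $\Gamma$ is $C^*$--simple if and only if, for every
$a\in C_r^*(\Gamma)$, the norm-closed convex hull of the $\Gamma$--conjugates of
$a$ contains $\tau_0(a)1$ \cite{Haa16,Ken20}.
\item[(C2)] $\Gamma$ is $C^*$--simple if and only if no finite set is confining
for $\Gamma$ \cite{Ken20}. Equivalently, every amenable subgroup has conjugates
converging to $\{e\}$.
\item[(C3)] Normal subgroups of a $C^*$--simple group are $C^*$--simple
\cite[Theorem~1.4]{BKKO17}. In particular, the amenable ones are trivial.
\item[(C4)] Let $K\triangleleft G$ be $C^*$--simple with $C_G(K)=\{e\}$. For
every finite $D\subseteq G\setminus\{e\}$ and $\varepsilon>0$ there are
$k_1,\ldots,k_m\in K$ such that
$\|\frac1m\sum_i\lambda_G(r^{k_i})\|<\varepsilon$ for all $r\in D$
\cite[Corollary~3.2]{Amr21}.
\item[(C5)] For any group $G$, the closure of the conjugation orbit of a state of
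$C_r^*(G)$ contains a state vanishing on $\lambda(G\setminus S)$ for some
amenable $S\leq G$. If $G$ is $C^*$--simple, it contains $\tau_0$.
\end{enumerate}
The last fact is contained in the arguments of \cite{Haa16,Ken20}. One extends
the state to $C(\partial_FG)\rtimes_rG$, where $\partial_FG$ is the Furstenberg
boundary. Some limit of its conjugates restricts to a point mass $\delta_x$ on
$C(\partial_FG)$, and hence vanishes at $\lambda(g)$ whenever $gx\neq x$. The
stabilizer of $x$ is amenable \cite{BKKO17}. The second sentence of (C5) then
follows from (C2).

\subsection{Averaging}
For a probability measure $p$ on $\Gamma$, let
\[
 \varphi_p(g)=\langle\lambda(g)\sqrt p,\sqrt p\,\rangle
 =\sum_{x\in\Gamma}\sqrt{p(g^{-1}x)p(x)}.
\]
Let $\cT\subseteq[0,1]^\Gamma$ be the closure of the set of these functions. It
is compact and invariant under conjugation. Its members are symmetric and
positive definite, and they define states of $C_r^*(\Gamma)$. If $S$ is amenable,
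then $1_S\in\cT$, as one sees from a F\o lner sequence.

\begin{definition}
A subgroup $L\leq\Gamma$ \emph{averages out} a set $Q\subseteq\Gamma$ if
$\inf_{l\in L}\varphi[D^l]=0$ for every $\varphi\in\cT$ and every finite
$D\subseteq Q$.
\end{definition}

By compactness, this holds exactly when every $\varphi\in\cT$ has a limit of
$L$--conjugates which vanishes on $Q$. In that case every amenable subgroup of
$\Gamma$ has a limit of $L$--conjugates which is disjoint from $Q$.

\begin{lemma}\label{lem:normal}
A $C^*$--simple subgroup $K\leq\Gamma$ averages out
$N_\Gamma(K)\setminus C_\Gamma(K)$, and in particular $K\setminus\{e\}$.
\end{lemma}
\begin{proof}
Since $K$ has trivial centre, it embeds in $G=N_\Gamma(K)/C_\Gamma(K)$ as a
normal subgroup with trivial centralizer. Apply (C4) in $G$. The norm of a
positive combination of group elements in the regular representation does not
decrease on passing to a quotient group: replace a vector by its
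$\ell^2$--norms along the cosets. So the estimate in (C4) holds in
$C_r^*(\Gamma)$ as well. Now apply the state $\varphi$.
\end{proof}

The next lemma is a substitute for the join of two amenable subgroups, which need
not be amenable. Given an amenable subgroup $S$, fix uniform measures $q_n$ on a
left F\o lner sequence of $S$ and a free ultrafilter $\mathcal V$ on $\mathbb N$.
For a bounded function $f$ on $\Gamma$, put
\[
 (\Av_Sf)(g)=\lim_{n\to\mathcal V}\sum_{s\in S}q_n(s)f(g^s).
\]

\begin{lemma}\label{lem:join}
For every $\psi\in\cT$ there is $\psi'\in\cT$ such that $\psi'\geq\Av_S\psi$ and
$\psi'=1$ on $S$.
\end{lemma}
\begin{proof}
The map $p\mapsto\varphi_p(g)$ is concave. The measure $q_n*p$ is an average of
right translates of $q_n$, and also an average of left translates of $p$. Hence
\[
 \varphi_{q_n*p}(g)\geq\varphi_{q_n}(g)\qquad\text{and}\qquad
 \varphi_{q_n*p}(g)\geq\sum_sq_n(s)\varphi_p(g^s).
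\]
Let $\varphi_p$ tend to $\psi$ and take a cluster point of $\varphi_{q_n*p}$ in
$\cT$. Then let $n\to\mathcal V$.
\end{proof}

\subsection{Chains of subgroups}
Bray and Kennedy~\cite[Corollary~3.3]{BK26} proved that a generic member of a
uniformly recurrent subgroup of a $C^*$--simple group is $C^*$--simple. We need
a version of their result for chains of subgroups. The use of (C2) together with
Baire category is as in their work.

\begin{lemma}\label{lem:chain}
Let $P\leq\Lambda\leq\Gamma$, and suppose that $P$ averages out
$\Lambda\setminus\{e\}$. Let $\Omega$ be a minimal compact metrizable $P$--space
and let $M:\Omega\to\Sub(\Lambda)$ be a Borel map. Suppose that for each
$\omega$ the groups $M(p\omega)^p$, $p\in P$, are totally ordered by inclusion.
Then $M(\omega)$ is $C^*$--simple for a comeagre set of $\omega$.
\end{lemma}
\begin{proof}
Otherwise, by (C2), there is a finite set $F\subseteq\Lambda\setminus\{e\}$ such
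that the Borel set $Z=\{\omega:F\text{ is confining for }M(\omega)\}$ is not
meagre. Then $Z$ is comeagre in a nonempty open set. By minimality, a finite
union $\bigcup_ip_i^{-1}Z$ is comeagre, and so it contains a whole orbit
$P\omega$. Put $D=\bigcup_iF^{p_i}$. For each $p\in P$ there is $i$ with
$p_ip\omega\in Z$, and then $D^p$ is confining for $M(p_ip\omega)^{p_ip}$. Thus
every $P$--conjugate of $D$ is confining for some member of one chain.

Take finitely many such conjugates $D_1,\ldots,D_m$, numbered so that the
corresponding groups satisfy $M_1\supseteq\cdots\supseteq M_m$. Choose amenable
$S_j\leq M_j$ meeting $D_j^u$ for all $u\in M_j$. Starting from any
$\psi_0\in\cT$, use Lemma~\ref{lem:join} to find $\psi_j\in\cT$ with
$\psi_j\geq\Av_{S_j}\psi_{j-1}$ and $\psi_j=1$ on $S_j$. We claim that
\[
 \psi_j[D_i^u]\geq1\qquad\text{for all }i\leq j\text{ and }u\in M_i.
\]
For $i=j$ this holds by the choice of $S_j$. For $i<j$ it follows by induction,
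because $S_j\subseteq M_i$. In particular $\psi_m[D_i]\geq1$ for all $i$. By
compactness, some $\psi\in\cT$ satisfies $\psi[D^p]\geq1$ for every $p\in P$.
This contradicts the assumption on $P$.
\end{proof}

\subsection{Characters with disjoint supports}\label{ssec:characters}
This subsection is used only in \S\ref{ssec:end}. The first lemma is a variant of
Trofimov's results on bounded automorphisms of graphs~\cite{Tro84}. We prove it
by the rewriting argument of Dietzmann's lemma. That lemma says that a finite
conjugation-invariant set of torsion elements generates a finite group
(see~\cite{Rob96}).

\begin{lemma}\label{lem:bounded}
Let $G$ be generated by a symmetric conjugation-invariant set $C$, and let $G$
act on a set so that $Cx$ is finite for every point $x$.
\begin{enumerate}
\item The orbits of $[G,G]$ are finite.
\item If $\sup_x|Cx|<\infty$, then the permutation group induced by $G$ is
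amenable.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q\subseteq G$ be symmetric and conjugation invariant, and suppose that
$Qx=\{s_1x,\ldots,s_dx\}$ with $s_i\in Q$. We claim that
\begin{equation}\label{eq:dietzmann}
 \langle Q\rangle x=\langle s_1\rangle\cdots\langle s_d\rangle x.
\end{equation}
Consider a point $c_1\cdots c_\ell x$ with $c_i\in Q$. Replace the last letter by
some $s_i$, and move it to the front by conjugating the other letters. Repeating
this with the remaining letters, we write the point as
$s_{i_1}\cdots s_{i_\ell}x$. Choose $(i_1,\ldots,i_\ell)$ lexicographically
least. If $i_k>i_{k+1}$, we could move $s_{i_{k+1}}$ one place to the left and
rewrite the letters after it, obtaining a smaller sequence. So the indices are
nondecreasing, which proves \eqref{eq:dietzmann}.

(1) We may assume that the action is transitive. Joining $x$ to the points of
$Cx$ gives a connected, locally finite, $G$--invariant graph. Hence an element
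which fixes a point has only finite orbits. Let $Q$ be the set of elements of
$C^2$ which fix some point. By \eqref{eq:dietzmann}, the normal subgroup
$\langle Q\rangle$ has finite orbits. If $c,c'\in C$ and $cx=c'x$, then
$c^{-1}c'\in Q$. So $C$ has finite image in $G/\langle Q\rangle$, and the centre
of this quotient has finite index. By Schur's theorem the quotient has finite
commutator subgroup, and (1) follows.

(2) Let $n=\sup_x|Cx|$, and let $\mathcal D$ be the set of subgroups $D\leq G$
such that $C$ meets at most $n$ left cosets of $D$. It is compact and conjugation
invariant, and it contains all point stabilizers. Let $w\in[G,G]$. By (1) applied
to $G/D$, every $D\in\mathcal D$ contains a positive power of $w$. By
compactness, one power of $w$ lies in all of them, and so acts trivially.

Now let $Q$ be a symmetric union of finitely many conjugacy classes contained in
$[G,G]$. Its elements act with bounded order. They also have bounded length with
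respect to $C$, so $\sup_x|Qx|<\infty$. By \eqref{eq:dietzmann}, the orbits of
$\langle Q\rangle$ have bounded size. Thus $\langle Q\rangle$ acts through a
subgroup of a power of a finite group, and such a power is locally finite. Hence
the image of $[G,G]$ is locally finite.
\end{proof}

By a \emph{character} we mean a positive definite class function taking the value
$1$ at $e$.

\begin{proposition}\label{prop:characters}
Let $\Gamma$ have no nontrivial amenable normal subgroup, and let $\alpha,\beta$
be nonnegative characters with $\alpha\beta=\delta_e$. If $\alpha(h)>0$ and
$\beta(k)>0$, then $h$ and $k$ commute.
\end{proposition}
\begin{proof}
Let $C_h$ be the set of conjugates of $h^{\pm1}$ and let $G_h=\langle C_h\rangle$.
Define $C_k$ and $G_k$ likewise. If $\chi$ is a nonnegative character and
$\chi(g_1)=\cdots=\chi(g_m)=t$, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
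 t^2\leq\frac1{m^2}\sum_{i,j}\chi(g_i^{-1}g_j)
 \leq\frac1m+\max_{i<j}\chi(g_i^{-1}g_j).
\end{equation}
Fix $m$ with $m^{-1}+m^{-1/2}<\min\{\alpha(h),\beta(k)\}^2$. By the product
Ramsey theorem, there is $n$ with the following property. Every $2$--colouring of
the quadruples $(a<b;\,i<j)$ in $\{1,\ldots,n\}$ is constant on those with
$a,b\in I$ and $i,j\in J$, for some sets $I,J$ of size $m$.

We claim that for all $h_1,\ldots,h_n\in C_h$ and $k_1,\ldots,k_n\in C_k$ there
are $a<b$ and $i<j$ such that $x=k_a^{-1}k_b$ commutes with $y=h_i^{-1}h_j$.
Otherwise, one of $\alpha,\beta$ vanishes at each commutator
$c=x^{-1}yxy^{-1}$. Choose $I,J$ on which the same character vanishes
throughout, and suppose that it is $\beta$. The element
$(h_ixh_i^{-1})^{-1}(h_jxh_j^{-1})$ is conjugate to $c$. So \eqref{eq:cs},
applied to the elements $h_ixh_i^{-1}$ with $i\in J$, gives
$\beta(k_a^{-1}k_b)\leq m^{-1/2}$ for all $a<b$ in $I$. Applying \eqref{eq:cs} to
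the elements $k_a$, $a\in I$, now contradicts the choice of $m$. The case of
$\alpha$ is symmetric, since exchanging $x$ and $y$ replaces $c$ by a conjugate
of $c^{-1}$.

For an ultrafilter $\cU$ on $C_h$, let $D_\cU$ be the subgroup of all
$x\in\Gamma$ such that $g\mapsto gxg^{-1}$ is constant on a member of $\cU$.
Suppose that $k_1,\ldots,k_n\in C_k$ lie in distinct left cosets of $D_\cU$. For
$x=k_a^{-1}k_b$ with $a<b$, no fibre of $g\mapsto gxg^{-1}$ belongs to $\cU$. We
can therefore choose $h_1,\ldots,h_n\in C_h$ one after another so that, for each
such $x$, the elements $h_ixh_i^{-1}$ are distinct. This contradicts the claim.
So $C_k$ meets fewer than $n$ left cosets of each $D_\cU$. By
Lemma~\ref{lem:bounded}(2), $G_k$ acts on $\bigsqcup_\cU\Gamma/D_\cU$ through an
amenable group. The kernel of this action lies in the normal subgroup
\[
 \Delta=\bigcap_\cU D_\cU
 =\bigl\{x\in\Gamma:\{gxg^{-1}:g\in C_h\}\text{ is finite}\bigr\}.
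\]
Apply Lemma~\ref{lem:bounded}(1) to the conjugation action of $G_h$ on $\Delta$.
It shows that $\Delta\cap[G_h,G_h]$ is a group with finite conjugacy classes.
This normal subgroup is thus amenable, and hence trivial. It follows that
$G_k\cap[G_h,G_h]$ embeds in an amenable group, so it is trivial too. Then
$G_h\cap G_k$ is abelian, and hence trivial. So $G_h$ and $G_k$ commute.
\end{proof}

\section{Proof of the main result}\label{sec:main}
We first prove Theorem~\ref{thm:subgroups}. Suppose that it fails, and let
$\cP\subseteq\Sub(\Gamma)^2$ be the closure of the conjugacy class of a
counterexample $(H,S)$. From now on, a \emph{pair} is any element $(H,S)$ of
$\cP$, and $X$ is the compact set of first coordinates of pairs. In every pair,
$S$ is an amenable subgroup of $H$, and $S=\{e\}$ implies $H=\Gamma$. Note that
$(H,S^u)$ is again a pair when $u\in H$. Fix $g_0\in\Gamma$ lying outside some
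member of $X$.

For a finite set $D\subseteq\Gamma$, the pairs with $D\not\subseteq H$ form a
compact set on which $S\neq\{e\}$. So there is a finite set
$F(D)\subseteq\Gamma\setminus\{e\}$ meeting all these $S$. Since $\cP$ is
invariant,
\begin{equation}\label{eq:witness}
 D^\gamma\not\subseteq H\quad\Longrightarrow\quad
 F(D)^\gamma\cap S\neq\varnothing
 \qquad\bigl((H,S)\in\cP,\ \gamma\in\Gamma\bigr).
\end{equation}
We fix, once and for all, the finite sets
\begin{gather*}
 B_0=\{g_0\},\qquad B_1=F(B_0),\qquad B_2=F(B_1),\\
 B=B_0\cup B_1\cup B_2,\qquad B_3=F(B),\qquad B_4=F(B_3).
\end{gather*}

\subsection{Admissible subgroups}
\begin{definition}
A subgroup $K\leq\Gamma$ is \emph{closed} if it is an intersection of members of
$X$ (the empty intersection being $\Gamma$). It is \emph{admissible} if it is
closed and $C^*$--simple, and $S\cap K$ is infinite for every pair $(H,S)$ with
$K\not\subseteq H$.
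\end{definition}

For any subgroup $K$, define
\[
 K^\circ=\langle g_0^\gamma:\gamma\in\Gamma,\ B^\gamma\subseteq K\rangle,\qquad
 \widehat K=\bigcap\{H\in X:K^\circ\subseteq H\},\qquad
 W(K)=C_\Gamma(\widehat K).
\]
These operations commute with conjugation, so $K$ normalizes all three groups.
The map $K\mapsto W(K)$ reverses inclusions. It is also Borel. Indeed,
$K^\circ\subseteq H$ is a closed condition on $(K,H)$, so $\{K:g\notin\widehat
K\}$ is closed by compactness of $X$. Moreover, $w\in W(K)$ exactly when
$g\notin\widehat K$ for all $g$ not commuting with $w$.

\begin{lemma}\label{lem:admissible}
If $K$ is closed and $C^*$--simple, then $\widehat K$ is admissible.
\end{lemma}
\begin{proof}
The closed group $\widehat K$ is a normal subgroup of $K$, so it is
$C^*$--simple. Put $C=C_K(K^\circ)$ and $R=C_K(C)\supseteq K^\circ$. The groups
$K^\circ$ and $C$ are normal in $K$, hence $C^*$--simple. In particular
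$R\cap C$, the centre of $C$, is trivial. By Lemma~\ref{lem:normal}, $C$ averages
out $K\setminus R$ and $K^\circ$ averages out $K\setminus C$.

Fix $\gamma$ with $B^\gamma\subseteq K$. We claim that for $i=0,1$ and every pair
$(H,S)$,
\begin{equation}\label{eq:cut}
 B_i^\gamma\cap R\not\subseteq H\quad\Longrightarrow\quad
 B_{i+1}^\gamma\cap R\cap S\neq\varnothing.
\end{equation}
Choose $c\in C$ such that $(B_{i+1}^\gamma\setminus R)^c$ misses $S$. Since $c$
centralizes $R$, we have $B_i^{\gamma c}\not\subseteq H$. By \eqref{eq:witness},
$S$ meets $B_{i+1}^{\gamma c}$. So it meets
$(B_{i+1}^\gamma\cap R)^c=B_{i+1}^\gamma\cap R$, as claimed.

Next, $B_1^\gamma\cap R\subseteq\widehat K$. If not, there is a pair $(H,S)$ with
$K^\circ\subseteq H$ and $B_1^\gamma\cap R\not\subseteq H$. By \eqref{eq:cut},
the set $B_2^\gamma\cap R$ meets $S^u$ for every $u\in K^\circ$. This is
impossible, because this finite set lies in $K\setminus C$.

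Now let $(H,S)$ be a pair with $\widehat K\not\subseteq H$. Then
$K^\circ\not\subseteq H$, so $g_0^\gamma\notin H$ for some $\gamma$ with
$B^\gamma\subseteq K$. By \eqref{eq:cut} and the preceding paragraph,
$S\cap\widehat K\neq\{e\}$.

Suppose that $T=S\cap\widehat K$ is finite for one such pair, and choose the pair
with $|T|$ least. Let $\mathcal O$ be its $\widehat K$--orbit. For a finite set
$D\subseteq\widehat K$, the pairs $(H',S')\in\mathcal O$ with
$D\not\subseteq H'$ give only finitely many groups $S'\cap\widehat K$. Indeed, a
limit of distinct groups of order $|T|$ has smaller order, and
$D\not\subseteq H'$ is a closed condition. Given
$(H_1,S_1),\ldots,(H_m,S_m)\in\mathcal O$, choose a finite set
$D\subseteq\widehat K$ which contains each $T_i=S_i\cap\widehat K$ and lies in
no $H_i$. Then $D$ lies in no $\langle D\rangle$--conjugate of $H_i$, so $T_i$
has finitely many $\langle D\rangle$--conjugates. By Dietzmann's lemma,
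$\langle T_1,\ldots,T_m\rangle$ is finite. Thus the normal closure of $T$ in
$\widehat K$ is nontrivial and locally finite, contradicting (C3).
\end{proof}

\subsection{Centralizers}
Lemma~\ref{lem:normal} deals with elements that normalize a given subgroup. For
an admissible subgroup, we can also average out the elements that do not.

\begin{lemma}\label{lem:outside}
Let $K$ be admissible, let $K\leq L\leq\Gamma$, and let
$D\subseteq\Gamma\setminus N_\Gamma(K)$ be finite. Assume that one of the
following holds.
\begin{enumerate}
\item[(a)] $D\subseteq L$.
\item[(b)] Every $H\in X$ containing $K$ occurs in a pair $(H,S)$ with
$S\subseteq L$.
\end{enumerate}
Then $L$ averages out $D$.
\end{lemma}
\begin{proof}
The functions in $\cT$ are symmetric. After inverting some elements of $D$, we
may therefore assume that $K^r\not\subseteq K$ for all $r\in D$. Since $K$ is
closed, there are $H_1,\ldots,H_m\in X$ containing $K$ such that each $r\in D$
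satisfies $K^r\not\subseteq H_j$ for some $j$. Let $j(r)$ be the least such
index. Choose pairs $(H_j,S_j)$, with $S_j\subseteq L$ in case (b), and put
\[
 L_j=L\cap H_1\cap\cdots\cap H_j\supseteq K,\qquad T_j=S_j\cap L_j.
\]

Fix $n\geq1$. For each pair $(H_{j(r)},S)$, the group $S\cap K^r$ is infinite,
because $K^r$ is admissible. By compactness, there is a finite set
$F_0\subseteq K$ such that $|F_0^r\cap S|\geq n$ for all $r\in D$ and all such
pairs. Put $F=F_0^{-1}F_0\setminus\{e\}$.

Let $r\in D$, $j=j(r)$ and $u\in L_j$. There are distinct
$z_1,\ldots,z_n\in F_0$ with $z_i^r\in uS_ju^{-1}\subseteq H_j$. These elements
$z_i^r$ lie in $H_1,\ldots,H_{j-1}$ by the choice of $j(r)$. They also lie in
$L$: in case (a) because $r\in L$, and in case (b) because
$uS_ju^{-1}\subseteq L$. Hence $z_i^{ru}\in T_j$.

Suppose that $\psi\in\cT$ equals $1$ on $T_j$, and write
$\psi(g^u)=\langle\pi(g)\xi,\xi\rangle$ for a unitary representation $\pi$ and a
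unit vector $\xi$. Then $\pi(z_i^r)$ fixes $\xi$, so $\pi(z_i)$ fixes
$\pi(r)\xi$. Thus $\langle\pi(r)\xi,\pi(z_i)\xi\rangle=\psi(r^u)$ for every $i$,
and
\begin{equation}\label{eq:recurrence}
 \psi(r^u)^2\leq\Bigl\|\frac1n\sum_{i=1}^n\pi(z_i)\xi\Bigr\|^2
 \leq\frac1n+\psi[F^u].
\end{equation}

Now let $\varphi\in\cT$ and put $f_0=\psi_0=\varphi$. For $j=1,\ldots,m$, put
$f_j=\Av_{T_j}f_{j-1}$, and use Lemma~\ref{lem:join} to choose $\psi_j\in\cT$
with $\psi_j\geq\Av_{T_j}\psi_{j-1}$ and $\psi_j=1$ on $T_j$. Then
$0\leq f_j\leq\psi_j$. We claim that
\[
 f_j(r^u)^2\leq\frac1n+\psi_j[F^u]
 \qquad\text{whenever }j(r)\leq j\text{ and }u\in L_{j(r)}.
\]
If $j(r)=j$, this follows from \eqref{eq:recurrence}. If $j(r)<j$, then
$T_j\subseteq L_{j(r)}$, and it follows from the case $j-1$ by Jensen's
inequality.

By Lemma~\ref{lem:normal}, there is $u\in K$ with $\psi_m[F^u]<1/n$. The function
$f_m$ is a limit of convex combinations of $L$--conjugates of $\varphi$.
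Therefore
\[
 \inf_{l\in L}\varphi[D^l]\leq f_m[D^u]\leq|D|\sqrt{2/n}.
\]
Since $n$ was arbitrary, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:centralizer}
Let $K$ be admissible and let $W=C_\Gamma(K)$.
\begin{enumerate}
\item Every $H\in X$ containing $K$ occurs in a pair $(H,S)$ with $S\subseteq W$.
\item If $W$ is $C^*$--simple, then $KW$ averages out $\Gamma\setminus\{e\}$.
\item If $W$ is $C^*$--simple and $g_0\in K$, then there is $H_0\in X$ with
$W\subseteq H_0$ and $g_0\notin H_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Start with any pair $(H,S)$. By Lemma~\ref{lem:outside}(a), $H$ averages out
$H\setminus N_\Gamma(K)$. Replacing $S$ by a limit of $H$--conjugates, we arrange
that $S\subseteq N_\Gamma(K)$. By Lemma~\ref{lem:normal}, a limit of
$K$--conjugates of this subgroup lies in $W$. Neither step changes $H$.

(2) Let $\varphi\in\cT$. By (1) and Lemma~\ref{lem:outside}(b), some limit of
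$KW$--conjugates of $\varphi$ is supported on $N_\Gamma(K)$. By
Lemma~\ref{lem:normal}, a limit of $K$--conjugates of that function is supported
on $W$. By the same lemma, a limit of $W$--conjugates of the result is
$\delta_e$.

(3) Take a pair $(H,S)$ with $g_0\notin H$. Some limit $(H',S')$ of its
$K$--conjugates satisfies $S'\cap K=\{e\}$, and then $K\subseteq H'$ by
admissibility. Since $K$ centralizes $W$, we have $H'\cap W=H\cap W$. By (1),
there is a pair $(H',S'')$ with $S''\subseteq W$. Choose $w_n\in W$ such that
$(S'')^{w_n}\to\{e\}$. Then $(H')^{w_n}\to\Gamma$, so $(H\cap W)^{w_n}\to W$. Any
cluster point $H_0$ of the sequence $H^{w_n}$ thus contains $W$. It does not
contain $g_0$, because $g_0$ commutes with every $w_n$.
\end{proof}

\subsection{Enlarging the centralizer}
\begin{proof}[Proof of Theorem~\ref{thm:subgroups}]
Call a subgroup $K$ \emph{good} if it is closed, it contains $B$, and both $K$
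and $W(K)$ are $C^*$--simple. The group $\Gamma$ is good by (C3). Choose a good
$K$ for which $|W(K)\cap B_4|$ is largest, and put $W=W(K)$. We shall construct a
good subgroup for which this number is larger.

By Lemma~\ref{lem:admissible}, the group $\widehat K\leq K$ is admissible, and it
contains $g_0$. By Proposition~\ref{prop:centralizer}, the group $P=KW$ averages
out $\Gamma\setminus\{e\}$, and there is $H_0\in X$ with $W\subseteq H_0$ and
$g_0\notin H_0$.

\smallskip\noindent
\textit{Step 1: a space of chains.}
List the $K$--conjugates of $H_0$ as $H_1,H_2,\ldots$, with repetitions allowed.
All of them contain $W$. Put $t(g)=\inf\{i:g\notin H_i\}\in\mathbb
N\cup\{\infty\}$, and let $\omega_0$ be the total preorder on $\Gamma$ in which
$g\preceq h$ means $t(g)\leq t(h)$. The total preorders form a compact subset of
$\{0,1\}^{\Gamma\times\Gamma}$. The group $\Gamma$ acts on it by the rule that
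$g\preceq_{p\omega}h$ if and only if $g^p\preceq_\omega h^p$. Let $\Omega$ be a
minimal closed $K$--invariant subset of $\overline{K\omega_0}$. Since $W$
normalizes every $H_i$, it acts trivially on $\overline{K\omega_0}$. So $\Omega$
is also a minimal $P$--space. Define
\[
\begin{aligned}
 M(\omega)&=\{g\in\Gamma:b\preceq_\omega g\text{ for some }b\in B\},\\
 M^+(\omega)&=\{g\in\Gamma:b\prec_\omega g\text{ for some }b\in B\}.
\end{aligned}
\]
These sets depend continuously on $\omega$. We claim that for every
$\omega\in\Omega$:
\begin{enumerate}
\item[(i)] $M(\omega)$ is a subgroup containing $B$;
\item[(ii)] $M^+(\omega)=M(\omega)\cap H$ for some $H\in X$ with
$B\not\subseteq H$;
\item[(iii)] for each $g\notin M(\omega)$ there is $H\in X$ with
$M(\omega)\cup W\subseteq H$ and $g\notin H$.
\end{enumerate}
Let $i$ be the first index with $B\not\subseteq H_i$. It exists because $H_0$
occurs in the list. Then $M(\omega_0)=\bigcap_{j<i}H_j$ and
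$M^+(\omega_0)=\bigcap_{j\leq i}H_j$, so (i)--(iii) hold for $\omega_0$. They
hold on $K\omega_0$, since each point of this orbit comes from another listing of
the same subgroups. They pass to limits because $X$ is compact.

\smallskip\noindent
\textit{Step 2: a generic chain.}
For $p\in P$, the groups $M(p\omega)^p$ and $M^+(p\omega)^p$ are upward closed
for $\preceq_\omega$. So for fixed $\omega$ they are totally ordered by
inclusion. Put $K_\omega=K\cap M(\omega)$. It follows that the groups
$(K_{k\omega})^k$, $k\in K$, form a chain. Each $W(K_\omega)$ contains $W$.
Hence, for $p=wk$ with $w\in W$ and $k\in K$, we have
$W(K_{p\omega})^p=W\bigl((K_{k\omega})^k\bigr)$, and these groups form a chain as
well.

We apply Lemma~\ref{lem:chain} three times: to $\omega\mapsto K_\omega$ for the
inclusion $K\leq K$, and to $\omega\mapsto M^+(\omega)$ and
$\omega\mapsto W(K_\omega)$ for the inclusion $P\leq\Gamma$. We obtain
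$\omega\in\Omega$ such that
\[
 K'=K_\omega,\qquad W'=W(K'),\qquad M^+=M^+(\omega)
\]
are all $C^*$--simple. Write $M=M(\omega)$. By (i) and (iii), $K'$ is closed and
contains $B$. Thus $K'$ is good, and $W\subseteq W'$.

\smallskip\noindent
\textit{Step 3: $B_3\not\subseteq M$.}
Suppose that $B_3\subseteq M$. Take $H$ as in (ii), and a pair $(H,S)$. For
$u\in M^+\subseteq H$ we have $B^u\not\subseteq H$, so $B_3^u$ meets $S$ by
\eqref{eq:witness}. Moreover, $B_3^u\cap S\subseteq M\cap H=M^+$. The amenable
subgroup $S\cap M^+$ therefore shows that $B_3$ is confining for $M^+$. This
contradicts (C2).

\smallskip\noindent
\textit{Step 4: $W'$ contains an element of $B_4\setminus W$.}
By Step~3 and (iii), there is $H\in X$ with $M\cup W\subseteq H$ and
$B_3\not\subseteq H$. The group $\widehat{K'}\subseteq M$ is admissible by
Lemma~\ref{lem:admissible}. So Proposition~\ref{prop:centralizer}(1) gives a pair
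$(H,S)$ with $S\subseteq W'$. Since $W$ is $C^*$--simple, there is $w\in W$ such
that $S^w$ misses $B_4\cap W$. As $w\in H\cap W'$, we see that $(H,S^w)$ is a
pair and $S^w\subseteq W'$. By \eqref{eq:witness}, $S^w$ contains an element of
$B_4$. This element lies in $W'\setminus W$.

Hence $|W'\cap B_4|>|W\cap B_4|$, contrary to the choice of $K$.
\end{proof}

\subsection{Recovering the normal subgroup}\label{ssec:end}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
By (C1), $A$ contains $1$. Assume first that $\Gamma$ is countable. Let $N$ be
given by Proposition~\ref{prop:inner}, and put $A^c=A'\cap C_r^*(N)$. For each
$g\in N$, write
\[
 \lambda(g)=u_gv_g\qquad\text{with unitaries }u_g\in A\text{ and }v_g\in A^c.
\]
Since $A$ is simple, its centre is trivial, so $u$ and $v$ are projective
representations of $N$. Hence $\alpha(g)=|\tau_0(u_g)|^2$ and
$\beta(g)=|\tau_0(v_g)|^2$ are characters of $N$.

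Let $a\in A$ and $b\in A^c$. For $g\in N$ we have
$\tau_0(\sigma_g(a)b)=\tau_0(u_gau_g^*b)=\tau_0(ab)$. Averaging over $N$ by (C1)
gives $\tau_0(ab)=\tau_0(a)\tau_0(b)$. In particular $\alpha\beta=\delta_e$. Let
$N_\alpha$ and $N_\beta$ be the normal subgroups of $N$ generated by the supports
of $\alpha$ and $\beta$. They commute by Proposition~\ref{prop:characters}. Their
intersection is therefore abelian, and so it is trivial by (C3).

For $a\in A$ and $g\in N\setminus N_\beta$ we have
\[
 \tau_0(a\lambda(g)^*)=\tau_0(au_g^*)\,\tau_0(v_g^*)=0.
\]
Thus $a$ and $E_{N_\beta}(a)$ have the same Fourier coefficients, and
$A\subseteq C_r^*(N_\beta)$. In the same way, $A^c\subseteq C_r^*(N_\alpha)$. If
$g\in N_\beta$, then
\[
 v_g=u_g^*\lambda(g)\in C_r^*(N_\beta)\cap C_r^*(N_\alpha)=\CC1,
\]
so $\lambda(g)\in A$. Therefore $A=C_r^*(N_\beta)$. The subgroup $N_\beta$ is
normal in $\Gamma$ because $A$ is invariant.

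Finally, let $\Gamma$ be arbitrary, and consider the normal subgroup
$N=\{g:\lambda(g)\in A\}$. Every countable subgroup lies in a countable
$C^*$--simple one. To see this, adjoin the group elements needed for the averages
in (C1) of a countable dense subset of its $C^*$--algebra, repeat countably many
times, and take the union. So each $a\in A$ lies in $C_r^*(\Gamma_0)$ for a
countable $C^*$--simple subgroup $\Gamma_0$. The countable case, applied to
$A\cap C_r^*(\Gamma_0)$, gives $a\in C_r^*(N\cap\Gamma_0)$. Hence $A=C_r^*(N)$.
\end{proof}

\end{document}
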